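# Sharp reconstruction thresholds for the hard-core model, colourings and hypergraph 2-colourings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hard-core model on the $d$-ary tree has reconstruction threshold $\lambda=(e^{\gamma_*}+o(1))\ln^2 d$, where $\gamma_*$ is the critical value of an explicit recursion. Even the order of this threshold was previously unknown. The same constant gives the thresholds $d=q(\ln q+\ln\ln q+\gamma_*+o(1))$ for $q$-colourings and $d=2^{k-1}(\ln k+\ln\ln k+\gamma_*+o(1))$ for 2-colourings of $k$-uniform hypertrees, as predicted by Budzynski and Semerjian. We also prove $2\sqrt2-2\le\gamma_*\le0.91$.

## 1. Introduction

We consider three broadcast processes.

* **Hard-core model.** Every vertex has $d$ children. The children of an occupied vertex (spin 1) are empty (spin 0). The children of an empty vertex are occupied independently with probability $\omega$. The fugacity is $\lambda=\omega(1-\omega)^{-d-1}$.
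* **Colourings.** Every vertex has $d$ children, or every vertex has an independent Poisson$(d)$ number of children. Each child independently receives a uniform colour in $\{1,\dots,q\}$ different from that of its parent.
* **Hypergraph 2-colourings.** Every vertex has $d$, or Poisson$(d)$, child edges, each containing $k-1$ new vertices. These are coloured uniformly from $\{1,2\}$, subject to the edge not being monochromatic. On trees this model is equivalent to NAE-$k$-SAT.

Let $P_a^n$ be the law of the first $n$ levels of the tree and the spins at depth $n$, given root spin $a$. There is *reconstruction* if $\|P_a^n-P_b^n\|_{TV}\not\to0$ for some $a,b$.

### Previous results

For the hard-core model, the best known bounds on the threshold are
$$\frac{(\ln2-o(1))\ln^2d}{2\ln\ln d}\le\lambda_R\le(e+o(1))\ln^2d .$$
The lower bound is due to Bhatnagar, Sly and Tetali [BST], and the upper bound to Brightwell and Winkler [BW].

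For colourings, write $d=q(\ln q+\ln\ln q+\gamma)$ with $q$ large. Sly [S2] proved non-reconstruction for $\gamma<1-\ln2\approx0.307$; see also [BVVW]. Reconstruction holds for $\gamma>1$ [MP, Se]. Sly and Zhang [SZ] replaced 1 by an unspecified smaller constant.

For hypergraph 2-colourings, Montanari, Restrepo and Tetali [MRT] found the leading term $2^{k-1}\ln k$.

Budzynski and Semerjian [BS] predicted that the last two models have the same third-order constant. They derived a limiting recursion non-rigorously, estimated its critical value as $0.871$, and bounded it below by $1+\ln(2\sqrt2-2)\approx0.812$. Wang, Yin, Yu and Zhang [WYYZ] recently proved the analogous threshold for a different model, random $k$-SAT. They also proved that the limiting recursion has a sharp transition, which overlaps with Proposition 3 below. Our proofs use no result of [BS] or [WYYZ].

### New results

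We write the limiting recursion as follows. Fix $t>0$ and let $W_1=1$. Given $W_n$ and an independent copy $W_n'$, let $(R_i)$ be a Poisson process on $(0,\infty)$ with intensity $t\,E[W_n\,\delta_{W_n'/W_n}]$, and put $W_{n+1}=\prod_i(1+R_i)$. Define
$$t_*=\sup\Big\{t:\ \sup_nE\sqrt{W_n}<\infty\Big\},\qquad\gamma_*=-\ln t_* .$$

**Theorem 1.** *We have $2\sqrt2-2\le\gamma_*\le0.91$. Fix $\gamma_-<\gamma_*<\gamma_+$.*

*(a) For large $d$, the hard-core model has non-reconstruction if $\lambda\le e^{\gamma_-}\ln^2d$ and reconstruction if $\lambda\ge e^{\gamma_+}\ln^2d$.*

*(b) For large $q$, colourings have non-reconstruction if $d\le q(\ln q+\ln\ln q+\gamma_-)$ and reconstruction if $d\ge q(\ln q+\ln\ln q+\gamma_+)$.*

*(c) For large $k$, hypergraph 2-colourings have non-reconstruction if $d\le2^{k-1}(\ln k+\ln\ln k+\gamma_-)$ and reconstruction if $d\ge2^{k-1}(\ln k+\ln\ln k+\gamma_+)$.*

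*Parts (b) and (c) hold for both regular and Poisson trees.*

We do not obtain a closed form for $\gamma_*$, and the value $0.871$ remains a numerical estimate.

Parts (a) and (b) also locate the onset of reconstruction on random graphs, by two known equivalences.

* For large $d$ and occupation density below $(2\ln d-(3+o(1))\ln\ln d)/d$, the hard-core model has reconstruction on the random regular graph if and only if it does on the tree [BST, Theorem 3].
* For large $q$ and $d$ below the condensation threshold, which is asymptotic to $2q\ln q$, colourings have reconstruction on the Erdős–Rényi graph of mean degree $d$ if and only if they do on the Poisson tree [CEJ]; see also [MRT].

### Method

We follow the strategy that Sly [S1] used for Potts models with fixed $q$. One replaces the posterior recursion by its large-degree limit for a bounded number of levels. One then finishes with moment inequalities that hold at every depth. In [S1] the limit is Gaussian and reduces to a map of one real variable. Here it is compound Poisson and infinite-dimensional, so approximation errors could accumulate with depth.

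The main additional tool is an exact identity
$$B_{n+1}=t\,e^{B_n-K_n}$$
for a rescaled Hellinger affinity $B_n$. The correction $K_n$ is *increasing in the depth*, by data processing. A lower bound on it at one fixed depth therefore controls all later depths. The hard-core model has two interacting scales of posterior odds, and there we use a Lyapunov function built from the limiting fixed point.

## 2. The limiting recursion

### Notation

Throughout, $s=\frac12+i\tau$ with $\tau$ real. A sum without an index runs over the outcomes of an observation. For a finite measure $\mu$ on $(0,\infty)$, with mass $|\mu|$, put
$$\langle f,\mu\rangle=\int f(R)R^{-1/2}\mu(dR).$$
Thus $\langle R^s,\mu\rangle$ is the Fourier transform of $\mu$ in the variable $\ln R$. Weak convergence means convergence against all bounded continuous functions. We write $*$ for multiplicative convolution and $\mu^\vee$ for the image of $\mu$ under $R\mapsto1/R$.

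The *overlap* of two finite measures on a countable set is
$$\mathcal O(P,Q)=\sum_{PQ>0}\sqrt{PQ}\;\delta_{Q/P}.$$
If $f(0)=0$, then $\langle f,\mathcal O(P,Q)\rangle=\sum_{P>0}Pf(Q/P)$.

Let $\mathcal C$ be the set of concave functions on $[0,\infty)$ with $0\le f(R)\le C\sqrt R$ for some $C$. These functions are nondecreasing. Write $\mu\preceq\mu'$ if $\langle f,\mu\rangle\le\langle f,\mu'\rangle$ for all $f\in\mathcal C$. Each $f\in\mathcal C$ equals $\int\min(R,z)\,(-f'')(dz)$, so
$$\langle f,\mu\rangle=\int\sqrt z\,U_\mu(z)\,(-f'')(dz),\qquad U_\mu(z)=\int\min\Big(\frac Rz,\frac zR\Big)^{1/2}\mu(dR).\tag{1}$$
Hence $\mu\preceq\mu'$ if and only if $U_\mu\le U_{\mu'}$. We use three facts about this order.

**(F1)** Convolution and reflection preserve $\preceq$, by the formula for $U_\mu$. Applying a common Markov kernel to $P$ and $Q$ increases $\mathcal O(P,Q)$, because it increases $\sum\min(Q,zP)$. In particular, overlaps of the laws $P_a^n$ increase with $n$.

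**(F2)** A $\preceq$-increasing sequence $\mu_n$ of bounded mass converges weakly, and $\lim U_{\mu_n}$ determines the limit. Indeed,
$$\int z^{i\tau}U_\mu(z)\,\frac{dz}z=\frac{\langle R^s,\mu\rangle}{\tau^2+1/4}.$$
By monotone convergence, $U_{\mu_n}$ converges in $L^1(dz/z)$. So the Fourier transforms of $\mu_n$ converge locally uniformly, and Lévy's theorem applies.

Call $\mu$ *regular* if $\langle1+R,\mu\rangle<\infty$. For such $\mu$, let $W=\prod(1+R_i)$ over a Poisson process of intensity $R^{-1/2}\mu(dR)$, and set $\Pi\mu=E[\sqrt W\,\delta_W]$. Then
$$\langle R^s,\Pi\mu\rangle=\exp\langle\psi_s,\mu\rangle,\qquad\psi_s(R)=(1+R)^s-1 .$$
Regularity is preserved by $\Pi$, convolution and reflection.

**(F3)** The map $\Pi$ preserves $\preceq$. To see this, construct $W_\theta$ from $(1-\theta)\mu+\theta\mu'$. Differentiating the Poisson expectation gives $\frac d{d\theta}E\min(W_\theta,z)=\langle f_\theta,\mu'-\mu\rangle$, where
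$$f_\theta(R)=E[\min(W_\theta(1+R),z)-\min(W_\theta,z)]$$
belongs to $\mathcal C$.

### The identity

Put $\psi=\psi_{1/2}$ and $p(R)=R/(1+R)$. Both lie in $\mathcal C$, and $\psi\le\min(R/2,\sqrt R)$. Define
$$\kappa_s(R)=\big((1+R)^s-R^s\big)\big((1+R)^{1-s}-1\big),\qquad\kappa=\kappa_{1/2}.$$
Integrating the derivative of $x^s$ gives $|\psi_s|\le2|s|\psi$ and $|\kappa_s|\le4|s|^2\kappa$.

**Lemma 2.** *We have $\kappa\in\mathcal C$, $\kappa\le p$ and $\kappa\le(3-2\sqrt2)\sqrt R$. If $\mu=\mu^\vee$, then*
$$\langle\psi_s+\psi_{1-s},\mu\rangle=\langle R^s,\mu\rangle-\langle\kappa_s,\mu\rangle.\tag{2}$$

*Proof.* Concavity follows from
$$\kappa''=\tfrac14(R(1+R))^{-3/2}\big[R^{3/2}+1-(1+R)^{3/2}\big]\le0 .$$
Also
$$\kappa=\frac p{(1+\sqrt p)(1+\sqrt{1-p})}=\frac{\sqrt R}{(1+p^{-1/2})(1+(1-p)^{-1/2})},$$
and the last denominator is at least $(1+\sqrt2)^2$. This gives both bounds.

For symmetric $\mu$ we have $\langle f,\mu\rangle=\langle Rf(1/R),\mu\rangle$. Now (2) follows from $\psi_s(R)+R\psi_{1-s}(1/R)=R^s-\kappa_s(R)$. ∎

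The recursion of Section 1 can be written
$$\alpha_0=0,\qquad\mu_n=\alpha_n*\alpha_n^\vee,\qquad\alpha_{n+1}=\sqrt t\,\Pi\mu_n,$$
where $\alpha_n=\sqrt t\,E[\sqrt{W_n}\,\delta_{W_n}]$ for $n\ge1$. By (F1) and (F3), $\alpha_n$ and $\mu_n$ increase with $n$. Put
$$G_n(s)=\langle R^s,\mu_n\rangle,\qquad B_n=|\mu_n|=|\alpha_n|^2,\qquad K_n=\langle\kappa,\mu_n\rangle .$$
Then $G_n(s)=|\langle R^s,\alpha_n\rangle|^2\ge0$, and
$$G_{n+1}(s)=t\exp\langle\psi_s+\psi_{1-s},\mu_n\rangle=t\exp\big(G_n(s)-\langle\kappa_s,\mu_n\rangle\big).\tag{3}$$
In particular $B_{n+1}=te^{B_n-K_n}$, and both $B_n$ and $K_n$ are nondecreasing.

**Proposition 3.**

*(i) If $t>t_*$, then $\langle p,\mu_n\rangle\to\infty$.*

*(ii) If $t<t_*$, then $\alpha_n\to\alpha$ and $\mu_n\to\mu=\alpha*\alpha^\vee$ weakly. Moreover $B=|\mu|<1$, and $B=te^{B-K}$ with $K=\lim K_n$.*

*Proof.* (i) Suppose that the increasing sequence $\langle p,\mu_n\rangle$ is bounded. Then $|\langle\kappa_s,\mu_n\rangle|\le C$ for all $n$ and all $|\tau|\le1$. Choose $A$ such that $te^{x-C}\ge x+1$ for $x\ge A$.

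Since $t>t_*$, some $B_n$ exceeds $A$. By continuity, $G_n(s)>A$ on an interval of $\tau$ around 0. By (3), $G_n\to\infty$ on that interval. The Fourier formula $\int e^{i\tau h}\operatorname{sech}(\pi\tau)\,d\tau=\operatorname{sech}(h/2)$ gives
$$\langle p,\mu_n\rangle=\int\frac{G_n(\frac12+i\tau)}{2\cosh\pi\tau}\,d\tau .$$
This tends to infinity by Fatou's lemma, a contradiction.

(ii) First take any $t$ with $\sup B_n<\infty$. The weak limits exist by (F2), and (3) passes to the limit. We claim that $B\le1$. Set
$$\Delta(\tau)=2\int_{R>1}\big(1-\cos(\tau\ln R)\big)\,d\mu,$$
$$\Delta_1(\tau)=2\int\sqrt{1+1/R}\,\big(1-\cos(\tau\ln(1+R))\big)\,d\mu .$$
By the symmetry of $\mu$ and the first equality in (3), $\Delta=B(1-e^{-\Delta_1})$. Hence $\Delta/\Delta_1\to B$ as $\tau\to0$.

On the other hand,
$$\frac{\Delta_1-\Delta}{\tau^2}\ge\int_{R>1}\frac{2\cos(\tau\ln R)-2\cos(\tau\ln(1+R))}{\tau^2}\,d\mu .$$
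The integrand converges to $\ln^2(1+R)-\ln^2R$ and is dominated in absolute value by this function, which is positive and bounded on $R>1$. So $\liminf(\Delta_1-\Delta)/\tau^2\ge0$. Also $\liminf\Delta_1/\tau^2>0$ by Fatou's lemma. Thus $\limsup\Delta/\Delta_1\le1$, which proves the claim.

If $t<t_*$, choose $t'>t$ with $\sup B_n(t')<\infty$. Induction using (F1) and (F3) gives $\mu_n(t)\preceq(t/t')\mu_n(t')$. Hence $B(t)\le t/t'<1$. ∎

### The bounds on $\gamma_*$

Let $\beta=2\sqrt2-2$. For $t<t_*$, Lemma 2 gives $K\le(1-\beta)B$. Since $B<1$ and $\beta<1$,
$$t=Be^{K-B}\le Be^{-\beta B}\le e^{-\beta}.$$
Thus $\gamma_*\ge\beta$.

Now take $t=e^{-0.91}=0.4025\ldots$. Then $B_2=te^{\beta t}=0.5618\ldots$. The measure $\mu_2/B_2$ is the law of $2^J$, where $J$ is the difference of two independent Poisson$(\sqrt2\,t)$ variables. In particular $EJ^2<1.14$.

For $|j|=0,1,2,3,4$, the ratio $\kappa(2^j)/2^{j/2}$ exceeds $0.1715,\ 0.1645,\ 0.1458,\ 0.1213,\ 0.0961$ respectively. It is therefore at least $0.1715-0.0071j^2$ for every integer $j$. So
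$$K_2\ge0.56\,(0.1715-0.0071\cdot1.14)>0.09 .$$
For $n\ge2$, the bound $B_n\le1$ now implies $B_{n+1}\le te^{1-K_2}\le1$. Hence $\gamma_*\le0.91$.

## 3. Colourings and hypergraph 2-colourings

We treat these two models together. The *pattern* of a child edge is the colouring of its new vertices.

* For colourings there are $q$ patterns. Put $m=q-1$, and call every pattern other than 1 a *neighbour* of 1.
* For hypergraphs put $m=k-1$ and $q=2^m$. Label the two constant patterns 1 and 2. The *neighbours* of 1 are the $m$ patterns differing from it at exactly one vertex.

In both models, root spin $a$ forbids exactly the pattern $a$. Put
$$D=\frac d{q-1},\qquad t_d=mDe^{-D}.$$
Reconstruction is monotone in $d$, since an observer can discard subtrees. It therefore suffices to let $m\to\infty$ with $D=\ln m+\ln\ln m-\ln t+o(1)$, so that $t_d\to t$. We prove reconstruction for $t<t_*$ and non-reconstruction for $t>t_*$.

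Let $S_c$ be the law of the depth-$n$ observations below the new vertices of an edge with pattern $c$. It equals $P_c^n$ for colourings and $\bigotimes_iP^n_{c_i}$ for hypergraphs. Put
$$T=\sum_cS_c,\qquad X_c=\frac{S_c}T,\qquad Q_a=\frac{T-S_a}{q-1},\qquad\rho_n=mD\,\mathcal O(P_1^n,P_2^n).$$
The measures $\rho_n$ are symmetric and increase with $n$. A sample from $P_a^{n+1}$ consists of independent samples from $Q_a$, one for each child edge. The number of child edges has generating function $F(z)=z^d$ or $F(z)=e^{d(z-1)}$.

In both models,
$$\sum TX_1X_2\le1/q.\tag{4}$$
For colourings this follows from symmetry and $\sum_{a\ne b}X_aX_b\le1-1/q$. For hypergraphs the left side equals $\eta_n^m$, where
$$\eta_n=\sum\frac{P_1^nP_2^n}{P_1^n+P_2^n}\le\frac12 .$$

Define
$$A_n(f)=D\sum_{T>S_1}(T-S_1)\,f\Big(\frac{S_1}{T-S_1}\Big).$$
Then $\sum T(1-X_1)^{1-s}=q-1+A_n(\psi_s)/D$. Apply the identity $vw=v+w-1+(1-v)(1-w)$ with $v=(1-X_1)^{1-s}$ and $w=(1-X_2)^s$. Using (4) and $|1-(1-x)^s|\le2|s|x$, we obtain
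$$\langle R^s,\rho_{n+1}\rangle=mD\,F\Big(\sum Q_1^{1-s}Q_2^s\Big)=mD\,F\Big(1+\frac{-D+A_n(\psi_s+\psi_{1-s})+O_s(D/q)}d\Big).\tag{5}$$
The error is uniform in $n$.

### Fixed depth

**Lemma 4.** *For fixed $n$, as $m\to\infty$, we have $\rho_n\to\mu_n$ weakly and $A_n(p)\to\langle p,\mu_n\rangle$.*

*Proof.* For a sample from $S_1$, let $\xi_n$ be the number of neighbours $c$ with $S_c>0$. Put $v_n=DE\xi_n$, so that $v_0=0$.

Say that an edge *excludes* spin $b$ if $b$ is the only pattern with positive likelihood. This forces $P_b^{n+1}=0$. Given root spin 1, each edge independently excludes a given $b\neq1$ with probability
$$\frac{P(\xi_n=0)}{q-1}\ge\frac{1-v_n/D}{q-1}.$$
For one edge, these events are disjoint for different $b$. It follows that
$$E\xi_{n+1}\le me^{-D+v_n},\qquad E[\xi_{n+1}(\xi_{n+1}-1)]\le m^2e^{-2D+2v_n}.$$
The second bound uses disjointness for colourings, and independence of the $m$ vertices for hypergraphs. Hence $v_{n+1}\le t_de^{v_n}$, and $E[\xi_n(\xi_n-1)]=O_n(D^{-2})$.

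For every neighbour $c$ we have $\mathcal O(S_c,S_1)=\mathcal O(P_2^n,P_1^n)$. On the event $\xi_n\le1$, at most one pattern other than 1 has positive likelihood, and it is a neighbour. So if $|f(R)|\le CR$, then
$$|A_n(f)-\langle f,\rho_n\rangle|\le CD\,E[(1+\xi_n)\mathbf 1_{\xi_n\ge2}]=O_{n,C}(1/D).\tag{6}$$

Now induct from $\rho_0=\mu_0=0$. If $\rho_n\to\mu_n$, then (5), (6) and $D^2/d\to0$ give
$$\langle R^s,\rho_{n+1}\rangle\to t\exp\langle\psi_s+\psi_{1-s},\mu_n\rangle=G_{n+1}(s).$$
Lévy's theorem gives $\rho_{n+1}\to\mu_{n+1}$. The last claim follows from (6) with $f=p$. ∎

### Reconstruction for $t<t_*$

The function $x\mapsto x\psi(y/x)$ is concave and vanishes at 0, so it is subadditive. It is also at most $\sqrt{xy}$. Therefore
$$A_n(\psi)\le\langle\psi,\rho_n\rangle+D\sum_{c\ne1,\ c\text{ not a neighbour}}\ \sum\sqrt{S_cS_1}.$$
The last term is zero for colourings. For hypergraphs it equals $D\sum_{j\ge2}\binom mj\big(|\rho_n|/(mD)\big)^j$, which is at most $1/D$ when $|\rho_n|\le1$.

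Now use (5) at $s=\frac12$, the bound $F(1+z/d)\le e^z$, and (2). Uniformly in $n$,
$$|\rho_n|\le1\quad\Longrightarrow\quad|\rho_{n+1}|\le t\exp\big(1-\langle\kappa,\rho_n\rangle+o(1)\big).\tag{7}$$

By Proposition 3, $te^{1-K}=Be^{1-B}<1$. Fix $N$ with $te^{1-K_N}<1$. For large $m$, Lemma 4 gives $|\rho_N|\le1$. Since $\kappa\in\mathcal C$, for all $n\ge N$ we have
$$\langle\kappa,\rho_n\rangle\ge\langle\kappa,\rho_N\rangle=K_N+o(1).$$
By (7) and induction, $|\rho_n|\le1$ for all $n\ge N$. Thus $\sum\sqrt{P_1^nP_2^n}\le1/(mD)$ at all these depths, which proves reconstruction.

### Non-reconstruction for $t>t_*$

Following [S1, S2], consider $x_n=\sum S_1^2/T\in[1/q,1]$, and put $y_n=(qx_n-1)/(q-1)\le x_n$. We have $D(1-x_n)=A_n(p)$. By (F1), $x_n$ and $y_n$ decrease to limits $x$ and $y$. Lemma 4 and Proposition 3(i) show that
$$u:=D(1-x)\to\infty\quad\text{as }m\to\infty.\tag{8}$$

Let $\bar E$ denote expectation when the observations below the child edges are independent with law $T/q$. The density $Z_a$ of $P_a^{n+1}$ is then the product over child edges of $\ell_a=q(1-X_a)/(q-1)$. Second-moment computations of this kind appear in [S2, GZ].

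We have $\bar E\ell_a=1$ and $\bar E\ell_a^2=1+y_n/(q-1)$. By (4), $\bar EX_1X_2\le q^{-2}$. Hence
$$1-(q-1)^{-2}\le\bar E\ell_1\ell_2\le1,$$
$$\operatorname{Cov}(\ell_1^2,\ell_2)=\Big(\frac q{q-1}\Big)^3\operatorname{Cov}(2X_1-X_1^2,X_2)\le\frac{2q}{(q-1)^3}.$$
Applying $F$ gives, uniformly in $n$,
$$1-o(1)\le\bar EZ_1Z_2\le1,\qquad\bar EZ_1^2\le e^{Dy_n},\qquad\bar EZ_1^2Z_2\le(1+o(1))e^{Dx_n}.\tag{9}$$
Note also that $e^{Dx}=mDe^{-u}/t_d$.

**Colourings.** The numbers $\ell_a$ are nonnegative with average 1. Maclaurin's inequality and symmetry give $\bar E\ell_1\ell_2\ell_3\le1$, so $\bar EZ_1Z_2Z_3\le1$. By Cauchy–Schwarz,
$$1-x_{n+1}=m\,\bar E\frac{Z_1Z_2}{\sum_aZ_a}\ge\frac{m(\bar EZ_1Z_2)^2}{2\bar EZ_1^2Z_2+q-2}.$$
Letting $n\to\infty$ gives
$$u\Big(\frac{2e^{-u}}{t_d}+\frac1D\Big)\ge1-o(1).$$
By (8), $u\ge(1-o(1))D$. Thus $y\le x=o(1)$.

Let $\bar Z=q^{-1}\sum_aZ_a$ and $\mathcal V=q^{-1}\sum_a(Z_a-\bar Z)^2\le q\bar Z^2$. Separating the cases $\bar Z\ge\frac12$ and $\bar Z<\frac12$ shows that
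$$\mathcal V/\bar Z\le2\mathcal V+2q(1-\bar Z)^2 .$$
By (9), both $\bar E\mathcal V$ and $q\bar E(1-\bar Z)^2$ are at most $e^{Dy_n}-1$. Since $my_{n+1}=\bar E[\mathcal V/\bar Z]$, we get
$$my\le4(e^{Dy}-1)\le4De^{Dy}\,y=m^{o(1)}y .$$
So $y=0$ for large $m$. The posterior of the root therefore converges to the uniform law in $L^2$, which is non-reconstruction.

**Hypergraphs.** Here $x_n=(1-\eta_n)^m$, and $\eta_n$ increases to a limit $\eta$. By Cauchy–Schwarz and (9),
$$\eta_{n+1}=\bar E\frac{Z_1Z_2}{Z_1+Z_2}\ge\frac{(\bar EZ_1Z_2)^2}{2\bar EZ_1^2Z_2}\ge\tfrac13e^{-Dx_n}.$$
If $m\eta\le1$, then $u\ge Dm\eta/2\ge t_de^u/6$, which contradicts (8). Hence $x\le e^{-m\eta}<\frac12$, and so $\eta\ge\frac13e^{-D/2}=m^{-1/2+o(1)}$.

Next use $1-F(z)\le d(1-z)$ and $(\sqrt{T-S_1}+\sqrt{T-S_2})^2\ge T$:
$$\begin{aligned}1-2\eta_{n+1}&=\frac12\sum\frac{(P_1^{n+1}-P_2^{n+1})^2}{P_1^{n+1}+P_2^{n+1}}\le\sum\Big(\sqrt{P_1^{n+1}}-\sqrt{P_2^{n+1}}\Big)^2\\&\le d\sum(\sqrt{Q_1}-\sqrt{Q_2})^2\le D\sum\frac{(S_1-S_2)^2}T\\&=2D\big((1-\eta_n)^m-\eta_n^m\big).\end{aligned}$$
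In the limit,
$$1-2\eta\le2Dm(1-\eta)^{m-1}(1-2\eta)=o(1)\,(1-2\eta).$$
So $\eta=\frac12$, which is non-reconstruction. This proves parts (b) and (c).

## 4. The hard-core model

Put $r=\omega/(1-\omega)$, $L=dr$ and $t_d=L^2/\lambda$. Then $\lambda=r(1+r)^d$. We have $P_a^{n+1}=Q_a^{\otimes d}$, where
$$Q_1=P_0^n,\qquad Q_0=(1-\omega)P_0^n+\omega P_1^n .$$

Reconstruction is monotone in $\omega$, and hence in $\lambda$. Indeed, for $\omega'<\omega$, suppose that a Markov kernel maps the pair $(P_0^n,P_1^n)$ at $\omega$ to the pair at $\omega'$. Apply it below each child. Then, with probability $1-\omega'/\omega$, replace the result by an independent sample of $P_0^n$ at $\omega'$. This gives such a kernel at depth $n+1$.

It therefore suffices to take $\lambda=t^{-1}\ln^2d$ with $t\ne t_*$ fixed. Then $L\sim\ln d$ and $t_d\to t$.

Let $R_n=rP_1^n/P_0^n$, and let $E_a$ denote expectation given root spin $a$. The odds satisfy $R_{n+1}=\lambda/\prod_{j=1}^d(1+R_{n,j})$, where $R_{n,j}$ belongs to the $j$th child. Given an occupied root,
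$$R_{n+1}=\frac\lambda{V_{n+1}},\qquad V_{n+1}=\prod_{j=1}^d(1+R_{n,j}),$$
where the $R_{n,j}$ are independent and distributed as $R_n$ under $P_0^n$.

In this section put $\rho_n=d\,\mathcal O(P_0^n,rP_1^n)$. These measures increase with $n$, and $\langle f,\rho_n\rangle=dE_0f(R_n)$ whenever $f(0)=0$. For $n\ge1$ we have $R_n\le\lambda$ and $E_0R_n=r$, and a change of measure gives
$$\rho_n=\sqrt{t_d}\;E\big[\sqrt{V_n}\,\delta_{\lambda/V_n}\big].\tag{10}$$

### Fixed depth

The limit here is a delayed version of the recursion of Section 2:
$$\tilde\alpha_0=\tilde\mu_0=0,\qquad\tilde\alpha_{n+1}=\sqrt t\,\Pi\tilde\mu_n,\qquad\tilde\mu_{n+1}=\tilde\alpha_n*\tilde\alpha_{n+1}^\vee .$$
By (F1) and (F3), both sequences increase. Hence $\tilde\alpha_n*\tilde\alpha_n^\vee\preceq\tilde\mu_{n+1}\preceq\tilde\alpha_{n+1}*\tilde\alpha_{n+1}^\vee$. Induction now gives
$$\tilde\alpha_n\preceq\alpha_n\preceq\tilde\alpha_{2n},\qquad\tilde\mu_n\preceq\mu_n\preceq\tilde\mu_{2n+1}.\tag{11}$$
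If $t<t_*$, then (F2) shows that $\tilde\alpha_n\to\alpha$ and $\tilde\mu_n\to\mu$ weakly.

**Lemma 5.** *For fixed $n$, the measure $\rho_n$ is a sum of three measures with the following behaviour as $d\to\infty$.*

* *The image of the **top** part under $R\mapsto\lambda/R$ converges weakly to $\tilde\alpha_n$.*
* *The **middle** part converges weakly to $\tilde\mu_n$.*
* *The **bottom** part has bounded mass, and its mass on $[\varepsilon,\infty)$ tends to 0 for every $\varepsilon>0$.*

*In particular, $\langle\psi,\rho_n\rangle\to|\tilde\alpha_n|+\langle\psi,\tilde\mu_n\rangle$.*

*Proof.* We have $\rho_0=0$. Assume the claim for $n$. Split the measure $E_0[\sqrt{1+R_n}\,\delta_{1+R_n}]$ as $\sigma_++\sigma_-$, according to whether $R_n>\sqrt\lambda$ or $R_n\le\sqrt\lambda$.

By the induction hypothesis, the image of $d\cdot\sigma_+$ under $v\mapsto\lambda/v$ converges weakly to $\tilde\alpha_n$. Also
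$$d\,P_0^n(R_n>\sqrt\lambda)\le\lambda^{-1/4}|\rho_n|\to0 .$$
The function $\psi_s(R)/\sqrt R$ is bounded, continuous and tends to 0 at 0. Therefore
$$\langle R^s,\sigma_-\rangle=1+\frac{\langle\psi_s,\tilde\mu_n\rangle+o(1)}d .$$
So $\sigma_-^{*(d-j)}\to\Pi\tilde\mu_n$ weakly for each fixed $j$.

By (10), $\rho_{n+1}$ is the image under $v\mapsto\lambda/v$ of
$$\sqrt{t_d}\sum_{j=0}^d\binom dj\sigma_+^{*j}*\sigma_-^{*(d-j)} .$$
The $j$th term has mass at most $C^{j+1}/j!$, uniformly in $d$. After $R$ is multiplied by $\lambda^{j-1}$, its contribution to $\rho_{n+1}$ converges weakly to $\tilde\alpha_n^{*j}*\tilde\alpha_{n+1}^\vee/j!$. Take $j=0$, $j=1$ and $j\ge2$ as the three parts.

The last assertion holds because $\psi(R)/\sqrt R$ tends to 1 at infinity and to 0 at 0. ∎

We will track the nondecreasing sequence
$$u_n=\langle p,\rho_n\rangle=dE_0p(R_n)=L\,E_1\frac1{1+R_n},\qquad u=\lim_nu_n .$$
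By Jensen's inequality, $u\le dp(r)=L/(1+r)$. Since $p$ is strictly concave and $R_n\le\lambda$, equality holds if and only if $E_0|R_n-r|\to0$. Thus
$$\text{non-reconstruction}\iff u=\frac L{1+r}.\tag{12}$$

### Non-reconstruction for $t>t_*$

Lemma 5, (11) and Proposition 3(i) show that $u\to\infty$ as $d\to\infty$.

Take $n\ge1$ and write $p_j=p(R_{n,j})$. Put $M=\sum_{j\ge2}p_j$ and $Y=\prod_{j\ge2}(1+R_{n,j})$. Insert the inequality
$$1\ge\sum_j\frac{p_j}{1+\sum_{i\ne j}p_i}$$
into $u_{n+1}=L\,E[(1+\lambda/V_{n+1})^{-1}]$. By symmetry and a change of measure,
$$u_{n+1}\ge Ld\,E\frac{R_{n,1}}{(1+M)(1+R_{n,1}+\lambda/Y)}=L^2\,E\frac1{(1+M)(1+\lambda/V_n+\lambda/Y)},$$
where $V_n$ is independent of $(M,Y)$.

We have $EM\le u$, and both $E[1/V_n]$ and $E[1/Y]$ are at most $e^{-u_{n-1}/2}$. Moreover $E[M/Y]\le EM\cdot E[1/Y]$, because $1/Y=\prod_{j\ge2}(1-p_j)$ and $E[p_j(1-p_j)]\le Ep_j\,E(1-p_j)$. Apply Jensen's inequality and let $n\to\infty$:
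$$u(1+u)\Big(\frac1{L^2}+\frac{2e^{-u/2}}{t_d}\Big)\ge1 .$$
Since $u\to\infty$, this forces $u\ge(1-o(1))L$. So the nonnegative number $y=L/(1+r)-u$ is $o(\ln d)$.

Jensen's inequality also gives $u_{n+1}\ge L/(1+\lambda(1-u_n/d)^d)$. In addition,
$$\lambda(1-u/d)^d=r\big(1+(1+r)y/d\big)^d\le re^{2y}.$$
Therefore
$$y\le\frac L{1+r}-\frac L{1+re^{2y}}\le2Lre^{2y}\,y=d^{-1+o(1)}y .$$
Hence $y=0$ for large $d$, and (12) gives non-reconstruction.

### Reconstruction for $t<t_*$

Let $b=|\alpha|=\sqrt B<1$. Define
$$\chi=p^{3/2},\qquad\Gamma(z)=\int\chi(z/w)\,\alpha(dw),\qquad c(R)=\chi(R)\,\Gamma(\lambda/R).$$
The function $\Gamma$ is positive and increases to $b$. Our Lyapunov function is the $\varphi\in\mathcal C$ determined by
$$-\varphi''(R)=R^{-3/2}c(R)=(1+R)^{-3/2}\,\Gamma(\lambda/R).$$
Let $N\ge1$ be a depth to be chosen. For $n\ge N$ put $\delta_n=\langle\varphi,\rho_n-\rho_N\rangle\ge0$.

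The function $U_{\rho_n}-U_{\rho_N}$ is nonnegative. It vanishes for $z\ge\lambda$, where both terms equal $L/\sqrt z$. By (1), for twice differentiable $f,g\in\mathcal C$,
$$-f''\le-g''\text{ on }(0,\lambda]\quad\Longrightarrow\quad\langle f,\rho_n-\rho_N\rangle\le\langle g,\rho_n-\rho_N\rangle.\tag{13}$$
Since $-\psi''=\frac14(1+R)^{-3/2}$, it follows that
$$4\Gamma(1)\langle\psi,\rho_n-\rho_N\rangle\le\delta_n\le4\langle\psi,\rho_n-\rho_N\rangle.\tag{14}$$
For fixed $N$ and large $d$, Lemma 5 and (11) give $\langle\psi,\rho_N\rangle\le2$.

**Step 1: change one child at a time.** Let $\Phi(v)=v\varphi(\lambda/v)$. Then $\Phi\in\mathcal C$ and $-\Phi''(v)=\sqrt\lambda\,v^{-3/2}c(\lambda/v)$. By (10), $\langle\varphi,\rho_{n+1}\rangle=(L/\lambda)E\Phi(V_{n+1})$.

Let $Y_j$ be a product of $j-1$ copies of $1+R_n$ and $d-j$ copies of $1+R_N$, all independent and sampled given an empty root. Telescoping gives
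$$\delta_{n+1}-\delta_{N+1}=\frac1d\sum_{j=1}^d\langle f_j,\rho_n-\rho_N\rangle,\tag{15}$$
where $f_j(R)=(L/\lambda)E[\Phi(Y_j(1+R))-\Phi(Y_j)]$. Each $f_j$ lies in $\mathcal C$, and
$$-f_j''(R)=(1+R)^{-3/2}H_j(R),\qquad H_j(R)=\sqrt{t_d}\,E\Big[\sqrt{Y_j}\;c\Big(\frac\lambda{Y_j(1+R)}\Big)\Big].$$

**Step 2: compare $H_j$ with $H_1$.** The function $h\mapsto c(e^h)$ and its first two derivatives are bounded by an absolute constant. So there is an absolute constant $C_0$ such that, for every $z>0$, both functions
$$v\mapsto C_0\sqrt v\pm\sqrt v\,c(z/v)\tag{16}$$
lie in $\mathcal C$.

For $f\in\mathcal C$, replacing a depth-$N$ factor of $Y_j$ by a depth-$n$ factor increases $Ef(Y_j)$. This is because $R\mapsto f(v(1+R))-f(v)$ lies in $\mathcal C$. Applying this to the functions (16) gives
$$|H_j(R)-H_1(R)|\le C_0\sqrt{t_d}\,\big(E\sqrt{Y_j}-E\sqrt{Y_1}\big)\le C_0\sqrt{t_d}\,e^{\langle\psi,\rho_n\rangle}\langle\psi,\rho_n-\rho_N\rangle .$$
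By (14), there is a constant $C_1$, depending only on $t$, such that
$$\delta_n\le1\quad\Longrightarrow\quad|H_j-H_1|\le C_1\delta_n.\tag{17}$$

The functions (16) are also nondecreasing. So adding a $d$th depth-$N$ factor to $Y_1$ changes $H_1$ by $O(1/d)$. By (10), uniformly in $R$,
$$H_1(R)=\int c\Big(\frac z{1+R}\Big)\rho_{N+1}(dz)+O(1/d).\tag{18}$$

**Step 3: bound $H_1$.** We claim that
$$\limsup_{N\to\infty}\ \limsup_{d\to\infty}\ \sup_{0<R\le\lambda}\big[H_1(R)-b\,\Gamma(\lambda/R)\big]\le0.\tag{19}$$

Split (18) as in Lemma 5. The bottom part contributes $o(1)$, since the integrand is at most $\chi(z)$. On the middle part, bound the integrand by $b\chi(z/(1+R))$. On the top part, substitute $z=\lambda/w$.

The resulting test functions are uniformly bounded and uniformly Lipschitz in $\ln z$ or $\ln w$. Weak convergence is uniform over such families. Up to an error that vanishes in the iterated limit, $H_1(R)$ is therefore at most $I(R)+bJ(R)$, where
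$$I(R)=\int\chi\Big(\frac\lambda{w(1+R)}\Big)\Gamma(w(1+R))\,\alpha(dw),\qquad J(R)=\int\chi\Big(\frac z{1+R}\Big)\mu(dz).$$

If $R>\sqrt\lambda$, then $J(R)\le J(\sqrt\lambda)=o(1)$. Also $I(R)\le b\,\Gamma(\lambda/R)$, because $\Gamma\le b$.

If $R\le\sqrt\lambda$, use $\chi\le1$, the identity $\mu=\alpha*\alpha^\vee$, and $\chi(z)+\chi(1/z)\le1$. These give
$$I(R)\le\int\Gamma(w(1+R))\,\alpha(dw)=\int\chi\Big(\frac{1+R}z\Big)\mu(dz)\le b^2-J(R).$$
So $I+bJ\le b^2$, while $\Gamma(\lambda/R)\ge\Gamma(\sqrt\lambda)\to b$. This proves (19).

**Step 4: close the induction.** Put $\theta=(1+b)/2<1$. Choose $\delta\in(0,1]$ with $(C_1+1)\delta\le(\theta-b)\Gamma(1)$. Then fix $N$ so large that, for all large $d$,
$$H_1(R)\le b\,\Gamma(\lambda/R)+\delta\ \text{ on }(0,\lambda],\qquad\delta_{N+1}\le(1-\theta)\delta .$$
The first condition is possible by (19). The second is possible by (14) and Lemma 5, because $|\tilde\alpha_N|+\langle\psi,\tilde\mu_N\rangle$ converges as $N\to\infty$.

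Suppose that $\delta_n\le\delta$. By (17) and $\Gamma(\lambda/R)\ge\Gamma(1)$, we have $H_j(R)\le\theta\,\Gamma(\lambda/R)$ on $(0,\lambda]$. That is, $-f_j''\le-\theta\varphi''$ there. By (13) and (15),
$$\delta_{n+1}\le\delta_{N+1}+\theta\delta_n\le\delta .$$
Since $\delta_N=0$, we get $\delta_n\le\delta$ for all $n\ge N$.

Finally, $p\le2\psi$ and (14) give $u\le4+\delta/(2\Gamma(1))$. This bound does not depend on $d$, whereas $L/(1+r)\to\infty$. By (12), there is reconstruction for large $d$. This proves part (a) and completes the proof of Theorem 1. ∎
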